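# Complementary eigenvalue bounds without averaging: sharp Weyl remainders on Lipschitz and convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harrell, Provenzano and Stubbe proved reverse Berezin–Li–Yau and Kröger inequalities for means of Laplace eigenvalues, with a correction term of the right order. We show that such bounds hold for every individual Dirichlet and Neumann eigenvalue of every bounded Lipschitz domain. Equivalently, we remove the logarithm from Courant's remainder estimate in Weyl's law. On convex domains the constant depends only on the dimension. For means on convex domains we obtain the sharp second term with a uniform remainder. This remainder is optimal for Riesz exponents $\gamma>1$, and optimal up to a squared logarithm for $\gamma=1$.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded and open. Let $H$ be the Dirichlet or Neumann Laplacian on $\Omega$, with eigenvalues $E_1\le E_2\le\cdots$ and real orthonormal eigenfunctions $u_j$. Put $\sigma=-1$ in the Dirichlet case and $\sigma=+1$ in the Neumann case. Write
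$$N(z)=\#\{j:E_j\le z\},\qquad R_\gamma(z)=\sum_j(z-E_j)_+^\gamma,$$
$$L_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\Gamma(\gamma+1+d/2)},\qquad W_k=\Big(\frac{k}{L_{0,d}|\Omega|}\Big)^{2/d}.$$
Let $\delta(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$, let $r=\max\delta$ be the inradius, and let $p=|\partial\Omega|/|\Omega|$. Sets such as $\{\delta<s\}$ are understood as subsets of $\Omega$. Constants $C,c$ depend only on $d$ and $\gamma$, unless a subscript indicates otherwise.

### Known results

Harrell, Provenzano and Stubbe [HPS] proved that the Dirichlet eigenvalues of a convex domain satisfy
$$\frac1k\sum_{j\le k}E_j\le \frac d{d+2}W_k+\sqrt{\frac8{d+2}}\;p\sqrt{W_k}+4p^2. \tag{1.1}$$
They proved the same bound, with $o(k^{1/d})$ in place of $4p^2$, whenever $|\{\delta<s\}|/s\to|\partial\Omega|$ as $s\to0$. They also proved an analogous Neumann lower bound on $C^2$ domains. The second coefficient in (1.1) is more than twice the asymptotically correct one. For single eigenvalues they deduced $E_k=W_k+O(k^{3/(2d)})$, and noted that this misses the expected order $k^{1/d}$.

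*Means.* The best results are due to Frank and Larson [FL1, FL2]. For Lipschitz $\Omega$ and $\gamma>0$, [FL2, Theorem 1.1] states that
$$R_\gamma(z)=L_{\gamma,d}|\Omega|z^{\gamma+\frac d2}+\frac\sigma4L_{\gamma,d-1}|\partial\Omega|z^{\gamma+\frac{d-1}2}+o\big(z^{\gamma+\frac{d-1}2}\big). \tag{1.2}$$
For convex $\Omega$ and $\Lambda=r\sqrt z\ge1$, [FL2, Theorem 1.2] bounds the remainder by a constant multiple of $|\partial\Omega|z^{\gamma+(d-1)/2}$ times
$$\Lambda^{-\alpha/11}\ \ \text{(Dirichlet)},\qquad (1+\log\Lambda)^{-\alpha\max(1,\gamma)}\ \ \text{(Neumann)}. \tag{1.3}$$
Here $\alpha=1$ if $\gamma\ge1$, and $\alpha\in(0,\gamma)$ is arbitrary otherwise.

*Single eigenvalues.* The estimate $N(z)-L_{0,d}|\Omega|z^{d/2}=O(z^{(d-1)/2})$ is due to Seeley [S] for smooth boundaries; see also Ivrii [I]. Bronstein and Ivrii [BI] treat $C^1$ boundaries satisfying a Dini condition. For general Lipschitz or convex domains, the best two-sided bound I know of is Courant's $O(z^{(d-1)/2}\log z)$ [C]. Quantitative versions appear in [NS, FL2, JL]. Recent planar preprints give Pólya's Dirichlet inequality on simply connected domains [P], which goes in the direction opposite to (1.1), and an exact eigenphase formula for $N$ [B]. We use neither.

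### New results

**Theorem 1.**

**(a)** If $\Omega$ is Lipschitz, then for both boundary conditions, all $z\ge1$ and all $k\ge1$,
$$\big|N(z)-L_{0,d}|\Omega|z^{d/2}\big|\le C_\Omega\, z^{\frac{d-1}2},\qquad \big|\sqrt{E_k}-\sqrt{W_k}\big|\le C_\Omega .$$

**(b)** If $\Omega$ is convex, then for both boundary conditions, all $z\ge0$ and all $k\ge1$,
$$\big|N(z)-L_{0,d}|\Omega|z^{d/2}\big|\le C|\partial\Omega|\big(\sqrt z+r^{-1}\big)^{d-1},\qquad \big|\sqrt{E_k}-\sqrt{W_k}\big|\le Cp .$$
In the Dirichlet case the term $r^{-1}$ may be omitted.

**(c)** If $\mathcal M:=\sup_{s>0}|\{\delta<s\}|/s$ is finite, then in the Dirichlet case, for all $z\ge 0$,
$$\big|N(z)-L_{0,d}|\Omega|z^{d/2}\big|\le C\mathcal M\, z^{\frac{d-1}2}\log\log(16+r\sqrt z).$$

Part (b) gives $|E_k-W_k|\le C(p\sqrt{W_k}+p^2)$. This has the form of (1.1), but is two-sided and needs no averaging. Part (c) covers the whole Minkowski class of [HPS].

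**Theorem 2.** Let $\Omega$ be convex, $\gamma>0$ and $\Lambda=r\sqrt z\ge1$. For both boundary conditions,
$$\Big|R_\gamma(z)-L_{\gamma,d}|\Omega|z^{\gamma+\frac d2}-\frac\sigma4L_{\gamma,d-1}|\partial\Omega|z^{\gamma+\frac{d-1}2}\Big|\le C|\partial\Omega|z^{\gamma+\frac{d-1}2}\,\varepsilon_\gamma(\Lambda),$$
where
$$\varepsilon_\gamma(\Lambda)=\begin{cases}\Lambda^{-1},&\gamma>1,\\ \Lambda^{-1}\log^2(2\Lambda),&\gamma=1,\\ \Lambda^{-\gamma}\log(2\Lambda),&0<\gamma<1.\end{cases}$$

This improves both rates in (1.3) for every $\gamma>0$. It also gives (1.1) with the sharp second coefficient, at the cost of a logarithmic factor in the third term.

**Corollary 3.** For convex $\Omega$, both boundary conditions and all $k\ge1$,
$$\Big|\frac1k\sum_{j\le k}E_j-\frac d{d+2}W_k+\sigma\frac{L_{1,d-1}}{4L_{0,d}}\,p\sqrt{W_k}\Big|\le Cp^2\log^2\Big(2+\frac{\sqrt{W_k}}p\Big).$$

*Sharpness.* The order in Theorem 1(a) is optimal for every Lipschitz domain, since a remainder $o(z^{(d-1)/2})$ would contradict (1.2). In Theorem 2 the rate cannot be $o(\Lambda^{-1})$, because the heat trace of the unit cube, $((4\pi t)^{-1/2}+\sigma/2)^d+O(e^{-c/t})$, has a nonzero third term. I do not claim that the logarithmic factors, or the exponent for $\gamma<1$, are optimal. Unlike [HPS], I do not compute the constants.

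*Methods.* Theorem 1 uses the test functions $\chi e^{i\xi\cdot x}$ of [HPS]. It also uses Seeley's observation that a wave need only avoid the boundary in one time direction. This bounds the Weyl remainder by an integral of reciprocal chord lengths. On Lipschitz domains we control that integral by a square function estimate of Dorronsoro–Jones type [D, J]. Theorem 2 rests on a commutator identity in the spirit of Rellich's identity and the sum rules of [HS].

## 2. The Weyl remainder and chord lengths

Replacing $\Omega$ by $\sqrt z\,\Omega$ reduces all estimates to $z=1$. Let $H_0=-\Delta$ on $\mathbb R^d$.

We use Esseen's smoothing inequality [Pt, Ch. V, §1]. Let $\mu,\mu^0$ be finite positive measures on $\mathbb R$ of equal mass, and suppose $\mu^0$ has density at most $m$. Then for every $T>0$,
$$\sup_E|(\mu-\mu^0)((-\infty,E])|\le C\int_{-T}^T\frac{|\hat\mu(t)-\hat\mu^0(t)|}{|t|}\,dt+\frac{Cm}T. \tag{2.1}$$

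**Lemma 4.** Let $w\ge1$. Let $\chi\in C_c^\infty(\Omega)$ be real and supported in a ball of radius $w$, with $|\partial^\alpha\chi|\le Cw^{-|\alpha|}$ for $|\alpha|\le2d$. For $\omega\in S^{d-1}$ let $\ell_\chi(\omega)$ be the length of the component of $0$ in $\{t:\operatorname{supp}\chi+t\omega\subset\Omega\}$. Then
$$\Big|\sum_{E_j\le1}\|\chi u_j\|^2-L_{0,d}\|\chi\|^2\Big|\le Cw^d\Big(w^{-4/3}+\int_{S^{d-1}}\frac{d\omega}{\ell_\chi(\omega)}\Big).$$

*Proof.* Put $\phi_\xi=\chi e^{i\xi\cdot x}$. By Plancherel's theorem, the difference on the left equals
$$(2\pi)^{-d}\int_{\mathbb R^d}\big(\|1_{[0,1]}(H)\phi_\xi\|^2-\|1_{[0,1]}(H_0)\phi_\xi\|^2\big)\,d\xi .$$
For $|\xi|>2$, both norms are at most
$$(|\xi|^2-1)^{-d}\|(-\Delta-|\xi|^2)^d\phi_\xi\|\le Cw^{d/2}(w|\xi|)^{-d}.$$
These $\xi$ therefore contribute $O(w^{-d})$.

For the remaining $\xi$, fix $\omega$ and define the measure
$$\mu_\omega(I)=\int_0^2\|1_I(H)\phi_{\rho\omega}\|^2\rho^{d-1}d\rho .$$
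Define $\mu_\omega^0$ in the same way with $H_0$. The two measures have equal mass.

*Density of $\mu^0_\omega$.* We have $|\hat\chi|^2\le Cw^dk$, where $k(\eta)=w^d(1+w|\eta|)^{-4d}$. Hence
$$\mu^0_\omega(I)\le Cw^d\int_0^2\int_{|\eta|^2\in I}k(\eta-\rho\omega)\,d\eta\,\rho^{d-1}d\rho .$$
Since $k$ is radial, the right side does not depend on $\omega$. Averaging it over $\omega$ and using $d\ge2$ gives
$$\mu^0_\omega(I)\le Cw^d\int_{|\eta|^2\in I}k*1_{B(0,2)}\,d\eta\le Cw^d\int_{|\eta|^2\in I}\frac{d\eta}{(1+|\eta|)^{4d}}\le Cw^d|I| .$$

*Fourier transforms.* Let $\xi=\rho\omega$ with $0\le\rho\le2$, and put
$$v(t,x)=e^{i(\xi\cdot x-t|\xi|^2)}(\chi+it\Delta\chi)(x-2t\xi).$$
Then $v(0)=\phi_\xi$ and $\|(i\partial_t+\Delta)v\|=|t|\,\|\Delta^2\chi\|$. Moreover $v(t)\in C_c^\infty(\Omega)$ throughout at least one of the intervals $[0,\ell_\chi(\omega)/8)$ and $(-\ell_\chi(\omega)/8,0]$.

On that interval, Duhamel's formula shows that $e^{-itH}\phi_\xi$ and $e^{-itH_0}\phi_\xi$ both lie within $\frac12t^2\|\Delta^2\chi\|$ of $v(t)$. Thus
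$$|\langle\phi_\xi,e^{-itH}\phi_\xi\rangle-\langle\phi_\xi,e^{-itH_0}\phi_\xi\rangle|\le Ct^2w^{d-4}.$$
Replacing $t$ by $-t$ conjugates both inner products. The bound therefore holds for all $|t|<\ell_\chi(\omega)/8$, and for these $t$ we get $|\hat\mu_\omega(t)-\hat\mu^0_\omega(t)|\le Ct^2w^{d-4}$.

Apply (2.1) with $T=\min(w^{4/3},\ell_\chi(\omega)/8)$:
$$|(\mu_\omega-\mu^0_\omega)([0,1])|\le Cw^d(T^2w^{-4}+T^{-1})\le Cw^d\big(w^{-4/3}+\ell_\chi(\omega)^{-1}\big).$$
Integrating over $\omega$ finishes the proof. ∎

Let $\varrho:\Omega\to(0,\infty)$ be $\frac12$-Lipschitz with $\varrho\le\delta/2$. Define
$$\ell(x,\omega)=\text{length of the component of $0$ in }\{t:\delta(x+t\omega)>\varrho(x)\},$$
and put $e(x)=\sum_{E_j\le1}u_j(x)^2$.

**Proposition 5.**
$$\big|N(1)-L_{0,d}|\Omega|\big|\le C\int_{\{\varrho<5\}}(1+e)\,dx+C\int_{\{\varrho\ge3\}}\Big(\varrho^{-4/3}+\int_{S^{d-1}}\frac{d\omega}{\ell(x,\omega)}\Big)dx .$$

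*Proof.* The Whitney construction [Hö, §1.4] gives balls $B_i=B(x_i,w_i)$ with $w_i=\varrho(x_i)/4$ and overlap at most $C$. It also gives real $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i^2=1$ on $\Omega$ and $|\partial^\alpha\chi_i|\le C_\alpha w_i^{-|\alpha|}$.

For $x\in B_i$ we have $3w_i\le\varrho(x)\le5w_i$. Hence $B_i\subset B(x,\varrho(x))$, and so $\ell_{\chi_i}(\omega)\ge\ell(x,\omega)$. Now write
$$N(1)-L_{0,d}|\Omega|=\sum_i\int\chi_i^2\,(e-L_{0,d})\,dx .$$
Estimate the terms with $w_i<1$ trivially, and the others by Lemma 4. ∎

## 3. Standard facts about convex domains

Every bounded convex domain is a Hausdorff limit of smooth convex domains. Under this limit $|\Omega|$, $|\partial\Omega|$, $r$ and all Dirichlet and Neumann eigenvalues converge [He, §2.3]. Our constants are uniform, so **we assume from now on that convex domains are smooth.** Bounds on $N$ pass to the limit off the spectrum, and then everywhere by right continuity.

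Let $\Omega$ be convex, $\Omega_s=\{\delta>s\}$ and $B_s=B(0,s)$. The function $\delta$ is concave on $\Omega$, and $1\le pr\le d$. With an incentre at the origin, $(1-s/r)\Omega\subset\Omega_s$ for $s<r$, and $\Omega+B_s\subset(1+s/r)\Omega$. Since perimeter is monotone on convex sets,
$$(1-s/r)_+^{d-1}|\partial\Omega|\le|\partial\Omega_s|\le|\partial\Omega|\le|\partial(\Omega+B_s)|\le(1+s/r)^{d-1}|\partial\Omega|. \tag{3.1}$$
Volumes of layers are estimated by integrating (3.1). In particular $\mathcal M\le|\partial\Omega|$.

Put $V(y)=|\Omega\cap B(y,1)|$. For every ball $B$ of radius $\frac12$,
$$\int_{\Omega\cap B}V^{-1}dy\le1. \tag{3.2}$$

The heat kernel $h_t$ of $H$ satisfies
$$h_t(x,y)\le\frac{C}{|\Omega\cap B(y,\sqrt t)|}\le \frac{Ct^{-d/2}}{V(y)}\qquad(0<t\le1). \tag{3.3}$$
In the Dirichlet case this follows from domination by the free kernel. In the Neumann case it follows from the Li–Yau Gaussian upper bound [LY, Theorem 3.2] and volume doubling. We also need
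$$\int_\Omega|\nabla_yh_t|\,dx\le Ct^{-1/2}\quad(t>0),\qquad \int_\Omega|\nabla_yh_t|^2dx\le \frac{Ct^{-1-d/2}}{V(y)}\quad(0<t\le1). \tag{3.4}$$

These follow from Bernstein's argument. For real $u\in C_c^\infty(\Omega)$ and $v=e^{-tH}u$, the function $\Theta=v^2+2t|\nabla v|^2$ is a subsolution of the heat equation.

In the Neumann case, convexity gives $\partial_\nu\Theta\le0$ on $\partial\Omega$. Hence $\Theta\le e^{-tH}(u^2)$, and (3.4) follows by duality and (3.3).

In the Dirichlet case, comparison with supporting half-spaces gives $|\nabla v|\le(\pi t)^{-1/2}\|u\|_\infty$ on $\partial\Omega$. Hence $\Theta\le\|u\|_\infty^2$, which gives the first bound. The second follows by composing with $\|e^{-tH/2}\|_{2\to\infty}\le Ct^{-d/4}$.

## 4. Proof of Theorem 1

We use that $\int_{\{\delta\ge1\}}\delta^{-q}dx\le C_q\mathcal M$ for $q>1$. In the Dirichlet case $e\le C$ on every open set, by heat kernel domination.

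### Convex domains

Take $\varrho=\delta/2$. For $x,y\in\Omega$, concavity gives $\delta(\frac{x+y}2)>\varrho(x)$. So $\ell(x,\omega)$ is at least half the length of the chord of $\Omega$ through $x$ in direction $\omega$. Thus $1/\ell$ has integral at most $2$ along each chord. The projection of $\Omega$ onto $\omega^\perp$ has measure at most $|\partial\Omega|/2$, so
$$\int_\Omega\frac{dx}{\ell(x,\omega)}\le|\partial\Omega| .$$
Proposition 5 now gives the Dirichlet counting bound in (b).

In the Neumann case, $e\le C/V$ by (3.3). Take a maximal $\frac12$-separated subset of $\{\delta<10\}$. By (3.2), its cardinality bounds $\int_{\{\delta<10\}}V^{-1}$. By packing and (3.1), this cardinality is at most
$$C|(\Omega+B_1)\setminus\Omega_{11}|\le C(1+1/r)^{d-1}|\partial\Omega| .$$
This gives the Neumann counting bound.

### Finite Minkowski content

Take $\varrho=\frac12\min(\delta,\delta^{4/5})$. Since $\frac45\cdot\frac43>1$, all terms in Proposition 5 other than the chord term are at most $C\mathcal M$.

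Put $a_n=2^{(5/4)^n}$ for $n\ge0$. If $a_n\le\delta(x)<a_{n+1}$, then $\varrho(x)\le a_n/2$. Hence $\ell(x,\omega)$ is at least the length of the component $I$ of $\{\delta>a_n/2\}\cap(x+\mathbb R\omega)$ that contains $x$.

Each such $I$ therefore contributes at most $1$ to the line integral of $1/\ell$ over $\{a_n\le\delta<a_{n+1}\}$. Since $\delta$ is $1$-Lipschitz, $I$ also contains a subset of $\{\delta<a_n\}$ of length at least $a_n$. By Fubini's theorem,
$$\int_{\{a_n\le\delta<a_{n+1}\}}\frac{dx}{\ell(x,\omega)}\le\frac{|\{\delta<a_n\}|}{a_n}\le\mathcal M .$$
These layers cover $\{\varrho\ge3\}$, and at most $C\log\log(16+r)$ of them are nonempty. This proves (c).

### Lipschitz domains

**Lemma 6.** Let $g:\mathbb R^{d-1}\to\mathbb R$ be Lipschitz with compact support, and put $h(x)=x_d-g(x')$. Fix $\theta\in S^{d-2}$. For $h(x)>0$ and $m\in\mathbb R$ define
$$\tau_\pm=\inf\{t>0:h(x\pm t(\theta,m))\le h(x)/2\}\in(0,\infty],\qquad\tau=\max(\tau_+,\tau_-).$$
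Then
$$\int_{\{h>0\}}\int_{\mathbb R}\frac{dm\,dx}{\tau}\le C\|\nabla g\|_2^2 .$$

*Proof.* For $T\in2^{\mathbb Z}$ define a real function $a_T$ by $\hat a_T(\eta)=i(\eta\cdot\theta)1_{\{T|\eta\cdot\theta|\le1\}}\hat g(\eta)$. Put
$$D_T(x')=\sup_{|t|\le T}|g(x'+t\theta)-g(x')-a_T(x')t| .$$
Fix $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Apply the embedding $H^{3/4}(\mathbb R)\subset L^\infty$ in the variable $s=t/T$, and then Plancherel's theorem in $x'$. This gives
$$\int D_T^2\,dx'\le C\int|\hat g(\eta)|^2\,q(T\eta\cdot\theta)\,d\eta,$$
where
$$q(b)=\big\|\psi(s)\big(e^{ibs}-1-ibs1_{\{|b|\le1\}}\big)\big\|_{H^{3/4}(ds)}^2\le C\min(b^4,|b|^{3/2}).$$
Since $\sum_TT^{-2}q(Tb)\le Cb^2$, we obtain
$$\sum_TT^{-2}\int D_T^2\,dx'\le C\|\nabla g\|_2^2. \tag{4.1}$$

Now fix $x'$, and suppose that $T/2<\tau\le T$. At both $t=\tau_+$ and $t=-\tau_-$ we have $h(x+t(\theta,m))=h(x)/2$. At both points, therefore,
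$$\big|(m-a_T)t+h(x)/2\big|\le D_T .$$
At one of them $(m-a_T)t\ge0$, so $h(x)\le2D_T$. At one of them $|t|>T/2$, so $|m-a_T|\le4D_T/T$.

Thus the pairs $(h(x),m)$ with $T/2<\tau\le T$ form a set of area at most $16D_T^2/T$. It follows that
$$\iint\tau^{-1}dm\,dx_d\le32\sum_TT^{-2}D_T(x')^2 .$$
Integrate in $x'$ and apply (4.1). ∎

Let $\Omega$ be Lipschitz. Cover $\partial\Omega$ by finitely many balls $B(y_i,r_0)$ centred on $\partial\Omega$, chosen so that in each $B(y_i,7r_0)$ the set $\Omega$ agrees with a rotated set $\{h>0\}$ as in Lemma 6. Let $A$ bound the Lipschitz constants. Put $\kappa=\frac12(1+A^2)^{-1/2}$ and $\varrho=\kappa\delta$. On $\Omega\cap B(y_i,3r_0)$ we have $2\kappa h\le\delta\le h$.

If $\delta(x)\ge r_0$, then $\ell(x,\omega)\ge r_0$. Otherwise $x$ lies in some $B(y_i,2r_0)$. In that case, $|y-x|<r_0$ and $h(y)>h(x)/2$ together imply $\delta(y)>\varrho(x)$. So for $\omega=(\theta,m)/\sqrt{1+m^2}$ we have $\ell(x,\omega)\ge\min(r_0,\tau)$.

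Since $d\omega=(1+m^2)^{-d/2}dm\,d\theta$, Lemma 6 gives
$$\int_\Omega\int_{S^{d-1}}\frac{d\omega\,dx}{\ell(x,\omega)}<\infty .$$
Under $\Omega\mapsto\sqrt z\,\Omega$, this integral and the finite number $\mathcal M$ are both multiplied by $z^{(d-1)/2}$. Finally, for $z\ge1$ and both boundary conditions, $\sum_{E_j\le z}u_j(x)^2\le C_\Omega z^{d/2}$ on $\Omega$ [FL2, Propositions 2.2 and 2.3]. Proposition 5 applied to $\sqrt z\,\Omega$ gives the counting bound in (a).

### Individual eigenvalues

In cases (a) and (b) we have shown that
$$\Big|\frac{N(z)}{L_{0,d}|\Omega|}-z^{d/2}\Big|\le P(\sqrt z+P)^{d-1}\qquad(z\ge0),$$
with $P=C_\Omega$ and $P=Cp$ respectively. Let $s=\sqrt{E_k}$. Since $N(E_k-0)<k\le N(E_k)$, we get $|s^d-W_k^{d/2}|\le P(s+P)^{d-1}$.

If $s\ge P$, dividing by $s^{d-1}$ gives $|s-\sqrt{W_k}|\le CP$. If $s<P$, then $\sqrt{W_k}\le CP$, and the same conclusion holds. ∎

## 5. An approximate scaling identity

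In this section $\Omega$ is smooth and convex. For $T\ge1$, call a real function $F$ on $[0,\infty)$ **$T$-adapted** if:

1. $F(E)=G_0(T(E-1))$, with $G_0$ in a fixed bounded subset of the Schwartz space;
2. the Fourier transform of $s\mapsto F(s^2)$ is supported in $[-T,T]$.

Constants in this section may depend on that bounded set. Define
$$e_F(x)=\sum_jF(E_j)u_j(x)^2,\qquad a(F)=(2\pi)^{-d}\int F(|\xi|^2)\,d\xi,$$
$$\tilde e_F=e_F-a(F),\qquad\mathcal E(F)=\int_\Omega\tilde e_F\,dx .$$
Put $\mathcal DF=2EF'(E)$ and $\mathcal L=\mathcal D+d-1$. Then $a(\mathcal DF)=-d\,a(F)$. If $F$ is $T$-adapted, so is $T^{-1}\mathcal DF$.

**Proposition 7.** If $1\le T\le r/2$ and $F$ is $T$-adapted, then
$$|\mathcal E(\mathcal LF)|\le CT^2Y,\qquad\text{where }Y=r^{-1}|\partial\Omega|\log(2T).$$

In a half-space, scale invariance gives $\tilde e_{\mathcal DF}+d\tilde e_F+\delta\nabla\delta\cdot\nabla\tilde e_F=0$. The proof bounds the defect in this identity by the Hessian of $\delta$.

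### Step 1. Pointwise bounds

Let $n=d+2$ and
$$S(y)=\sum_j\frac{u_j(y)^2+|\nabla u_j(y)|^2}{(1+E_j)^{2n-2}(1+T|E_j-1|)^2}.$$
We claim that
$$S(y)\le\frac C{(1+\delta(y))V(y)}\qquad\text{if }\delta(y)\le3T. \tag{5.1}$$
Put $w=1+\delta(y)\le4T$. It suffices to show that for all $s\ge0$,
$$\sum_{|\sqrt{E_j}-s|\le1/w}\big(u_j(y)^2+|\nabla u_j(y)|^2\big)\le\frac{C(1+s)^{d+2}}{wV(y)}. \tag{5.2}$$
Indeed, on the window centred at $s=l/w$ we have $1+T|E_j-1|\ge c(1+|l-w|)$. Summing over $l=0,1,\dots$ then gives (5.1).

If $\delta(y)\le1$, then (5.2) follows from (3.3) and (3.4) with $t=(1+s)^{-2}$.

If $\delta(y)>1$, choose an even Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\psi\subset[-\frac14,\frac14]$. Put $f(\lambda)=\psi(w(\lambda-s))+\psi(w(\lambda+s))$. By finite propagation speed, the kernels of $f(\sqrt H)$ and $f(\sqrt{H_0})$ agree near $(y,y)$. So the left side of (5.2) is at most
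$$(2\pi)^{-d}\int f(|\xi|)(1+|\xi|^2)\,d\xi\le C(1+s)^{d+1}/w .$$
This proves (5.2).

Finite propagation speed also shows that $\tilde e_F$ and $\tilde e_{\mathcal DF}$ vanish where $\delta>T$. Since $|e_F|\le CS$ and $|a(F)|\le C/T$,
$$|\tilde e_F|+T^{-1}|\tilde e_{\mathcal DF}|\le\frac{C\,1_{\{\delta\le T\}}}{(1+\delta)V}. \tag{5.3}$$

### Step 2. Geometry

The Hessian $D^2\delta$ is a negative semidefinite measure, so $|D^2\delta|\le-\Delta\delta$. Integration by parts and (3.1) give, for every $s>0$,
$$\int_\Omega(2s-\delta)_+\,d(-\Delta\delta)=2s|\partial\Omega|-|\{\delta<2s\}|\le Cs^2|\partial\Omega|/r .$$
Thus $|D^2\delta|(\{\delta\le s\})\le Cs|\partial\Omega|/r$. Summing dyadically,
$$\int_{\{\delta\le3T\}}\frac{d|D^2\delta|}{1+\delta}\le CY. \tag{5.4}$$

We treat the narrow part $\mathcal B=\{x\in\Omega:\operatorname{dist}(x,\Omega_T)\ge3T\}$ separately. For $x\in\mathcal B$, the ball $B(x,T)$ lies in $(\Omega+B_T)\setminus(\Omega_T+B_{2T})$. Note that $\Omega_T+B_{2T}\subset\Omega+B_T$. By (3.1),
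$$|\Omega+B_T|-|\Omega_T|\le2T(1+T/r)^{d-1}|\partial\Omega|,$$
$$|\Omega_T+B_{2T}|-|\Omega_T|\ge2T(1-T/r)^{d-1}|\partial\Omega| .$$
So the set difference has volume at most $CT^2|\partial\Omega|/r$. By packing, $\mathcal B$ is covered by at most $CT^{2-d}|\partial\Omega|/r$ balls $B$ of radius $2T$.

For $1\le s\le2T$, the set $B\cap\{\delta<s\}$ is covered by $C(T/s)^{d-1}$ balls of radius $s/2$. Indeed, it lies within distance $s$ of $\partial(\Omega\cap2B)$. This boundary is the image of the sphere $\partial(2B)$ under the $1$-Lipschitz nearest-point projection onto $\overline{\Omega\cap2B}$.

Use (3.2) on $\{\delta<1\}$, and $V=|B_1|$ on the remaining dyadic layers. Each layer contributes at most $CT^{d-1}$ to the integral of $((1+\delta)V)^{-1}$ over $\Omega\cap B$. Since $\delta\le T$ on $\mathcal B$, we get
$$\int_{\mathcal B}\frac{dx}{(1+\delta)V}\le CTY. \tag{5.5}$$

Finally put
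$$U=\{y\in\Omega:\delta(y)\le3T,\ \operatorname{dist}(y,\Omega_T)\le6T\}.$$
For $y\in U$, the set $\Omega\cap B(y,7T)$ contains a ball of radius $T$. Contracting it towards $y$ by the factor $1/(7T)$ shows that $V(y)\ge c$. Hence
$$S\le C/(1+\delta)\quad\text{on }U. \tag{5.6}$$

### Step 3. A commutator identity

For a smooth matrix field $M$ on $\overline\Omega$, put $m=\operatorname{tr}M$ and
$$c_M(u,v)=\int_\Omega\big((M+M^{\mathsf T}-mI)\nabla u\cdot\nabla v+m\,(Hu)\,v\big)\,dy .$$
Let $F[E,E']$ denote the divided difference, with $F[E,E]=F'(E)$. For real $u,v\in C_c^\infty(\Omega)$ define the absolutely convergent sum
$$\mathcal T_M(u,v)=\sum_{j,k}F[E_j,E_k]\,c_M(u_j,u_k)\,\langle u,u_j\rangle\langle v,u_k\rangle .$$
Step 4 shows that this form has a continuous kernel on $\Omega\times\Omega$. Let $t_M(x)$ be its value at $(x,x)$.

Let $X$ be a smooth vector field on $\overline\Omega$ tangent to $\partial\Omega$. Take $M=DX-I$, and put $a_{jk}=\int(X\cdot\nabla u_j)u_k$. By tangency, $X\cdot\nabla u_j$ lies in the form domain of $H$ for either boundary condition. Therefore $E_ka_{jk}=\int\nabla(X\cdot\nabla u_j)\cdot\nabla u_k$.

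Symmetrize in $j,k$ and integrate by parts. There are no boundary terms, and we find
$$E_ka_{jk}+E_ja_{kj}=(2-d)E_j\delta_{jk}+\int(M+M^{\mathsf T}-mI)\nabla u_j\cdot\nabla u_k,$$
$$a_{jk}+a_{kj}=-d\,\delta_{jk}-\int m\,u_ju_k .$$
Subtracting $E_j$ times the second identity from the first gives
$$(E_k-E_j)a_{jk}=2E_j\delta_{jk}+c_M(u_j,u_k).$$
Multiplying by $F[E_j,E_k]$ yields $[F(H),X\cdot\nabla]=(\mathcal DF)(H)+\mathcal T_M$ as forms. The kernel of the commutator has diagonal $-X\cdot\nabla e_F-(\operatorname{div}X)e_F$. Using $a(\mathcal DF)=-d\,a(F)$, we conclude that
$$\tilde e_{\mathcal DF}+d\,\tilde e_F+X\cdot\nabla\tilde e_F=-m\,e_F-t_M\qquad\text{in }\Omega. \tag{5.7}$$

### Step 4. Estimating $t_M$

We show that there is a function $K\ge0$, independent of $M$, such that
$$|t_M(x)|\le|m(x)e_F(x)|+\int_{\Omega\cap B(x,2T)}|M(y)|K(x,y)\,dy \tag{5.8}$$
and
$$\int_UK(x,y)\,dx\le\frac{CT}{1+\delta(y)}\qquad(y\in U). \tag{5.9}$$

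We split the divided difference into products, as in the theory of double operator integrals [Pe]. Start from the elementary identity
$$F[E,E']=\frac{((\cdot+\alpha)^2F)[E,E']}{(E+\alpha)(E'+\alpha)}-\frac{F(E)}{E'+\alpha}-\frac{F(E')}{E+\alpha}. \tag{5.10}$$
Put $q(E)=(1+E)^{-1}$ and $F_l=q^{-l}F$. Applying (5.10) $n$ times with $\alpha=1$ gives
$$F[E,E']=q(E)^nq(E')^nF_{2n}[E,E']-\sum_{l=0}^{n-1}\big(F_l(E)q(E')^{l+1}+q(E)^{l+1}F_l(E')\big). \tag{5.11}$$

Here $F_{2n}(E)=G(T(E-1))$, with $G$ in a bounded set of Schwartz functions. The divided difference of a Schwartz function $f$ is the Fourier transform of a finite measure on $\mathbb R^2$, because $f[s,s']=\int_0^1f'(\theta s+(1-\theta)s')\,d\theta$. So (5.10) with $\alpha=i$ gives
$$(s+i)(s'+i)G[s,s']=\int e^{i(ts+t's')}d\nu(t,t'),\qquad\|\nu\|\le C .$$
The first term on the right of (5.11) therefore equals
$$T\int\Phi_t(E)\Phi_{t'}(E')\,d\nu(t,t'),\qquad\Phi_t(E)=\frac{q(E)^ne^{itT(E-1)}}{T(E-1)+i}.$$

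A product $\Phi(E)\Psi(E')$ contributes $c_M(\Phi(H)u,\Psi(H)v)$ to $\mathcal T_M(u,v)$. Let $k_\Phi$ be the kernel of $\Phi(H)$. The kernel of this contribution is $c_M(k_\Phi(x,\cdot),k_\Psi(x',\cdot))$. In the single case $\Phi=q$, $\Psi=F$, we interpret it using $Hq(H)=1-q(H)$; the identity operator produces the term $m(x)k_F(x,x')$.

All these kernels are continuous. Indeed, on a smooth domain:

- $k_{\Phi_t}(x,\cdot)$ is continuous in $x$ with values in $\operatorname{dom}H$, uniformly in $t$;
- $k_{q^{l+1}}(x,\cdot)$ is continuous in $x$ with values in $W^{1,1}(\Omega)$;
- $k_{F_l}$ is smooth up to the boundary.

For $x\ne y$ write $\langle\Phi\rangle=|k_\Phi|+|\nabla_yk_\Phi|+|\Delta_yk_\Phi|$. We have proved (5.8), so far with the integral over all of $\Omega$, for
$$K=CT\int\langle\Phi_t\rangle\langle\Phi_{t'}\rangle\,d|\nu|+C\sum_{l<n}\langle F_l\rangle\langle q^{l+1}\rangle .$$
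The factors satisfy
$$\int_\Omega\langle\Phi_t\rangle^2dx\le CS(y),\qquad\langle F_l\rangle\le C\sqrt{S(x)S(y)},\qquad\int_\Omega\langle q^{l+1}\rangle\,dx\le C .$$
The first bound follows from Parseval's identity, and the second from Cauchy–Schwarz. The third follows from the formula $q(H)^{l+1}=\frac1{l!}\int_0^\infty t^le^{-t}e^{-tH}dt$, together with $\int h_t\,dx\le1$, (3.4) and $Eq^{l+1}=q^l-q^{l+1}$. With (5.6) and $1+\delta\le4T$ on $U$, these bounds give (5.9).

It remains to restrict the integral in (5.8) to $B(x,2T)$. Write $F(s^2)=\int_0^T\beta(t)\cos(ts)\,dt$. Then
$$F[s^2,s'^2]=-\int_0^T\beta(t)\int_0^t\cos(\tau s)\,\frac{\sin((t-\tau)s')}{s'}\,d\tau\,dt .$$
So $\mathcal T_M(u,v)$ is a superposition of terms $c_M(\cos(\tau\sqrt H)u,\,\cdot\,)$ with $0\le\tau\le T$. By finite propagation speed, $t_M(x)=0$ whenever $M$ vanishes on $B(x,3T/2)$. By linearity, we may therefore multiply $M$ by a cutoff that equals $1$ on this ball and is supported in $B(x,2T)$. This proves (5.8).

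### Step 5. The vector field

Take a smooth cutoff $\vartheta$ with values in $[0,1]$ that equals $1$ near $\partial\Omega$ and is supported in a collar where $\delta$ is smooth. Let $\delta_\epsilon$ be a mollification of $\delta$. For small $\epsilon$ put $\varphi=\vartheta\delta+(1-\vartheta)\delta_\epsilon\in C^\infty(\overline\Omega)$.

Then $|\varphi-\delta|\le1$ and $|\nabla\varphi|\le2$, and $|\nabla\varphi|\to1$ almost everywhere as $\epsilon\to0$. On the support of $\vartheta$ we have $\varphi\to\delta$ in $C^2$. Elsewhere $|D^2\varphi|$ is bounded by the mollification of $|D^2\delta|$. So (5.4) gives
$$\limsup_{\epsilon\to0}I_\epsilon\le CY,\qquad I_\epsilon:=\int_{\{\delta\le3T\}}\frac{|D^2\varphi|}{1+\delta}\,dy. \tag{5.12}$$

For fixed $x\in\Omega$ with $\delta(x)\le T$, define
$$X_x(y)=y-x+\big[\varphi(y)-\nabla\varphi(y)\cdot(y-x)\big]\nabla\varphi(y).$$
On $\partial\Omega$ we have $\varphi=0$ and $\nabla\varphi$ is the inner unit normal, so $X_x$ is tangent. The gradient of the bracket is $-D^2\varphi(y)(y-x)$. Therefore
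$$|DX_x(y)-I|\le CT|D^2\varphi(y)|\qquad\text{for }|y-x|\le2T. \tag{5.13}$$
Also $X_x(x)=Z(x)$, where $Z=\varphi\nabla\varphi$. Put
$$J=\tilde e_{\mathcal DF}+d\,\tilde e_F+Z\cdot\nabla\tilde e_F,\qquad\zeta=\min\big(1,(4-\operatorname{dist}(\cdot,\Omega_T)/T)_+\big).$$

The function $J$ vanishes where $\delta>T$. If $\delta(x)\le T$ and $\zeta(x)>0$, then $\Omega\cap B(x,2T)\subset U$. For each such $x$, evaluate (5.7) at $x$ with $X=X_x$, and apply (5.8) and (5.13). Integrating in $x$ and using (5.6) and (5.9) gives
$$\int_\Omega\zeta|J|\,dx\le CT^2I_\epsilon .$$

Since $Z=0$ on $\partial\Omega$, integration by parts gives
$$\mathcal E(\mathcal LF)=\int\zeta J+\int\zeta(\operatorname{div}Z-1)\tilde e_F+\int(Z\cdot\nabla\zeta)\tilde e_F+\int(1-\zeta)\tilde e_{\mathcal LF}.$$
We have $\operatorname{div}Z-1=\varphi\Delta\varphi+|\nabla\varphi|^2-1$. By (5.3) and $V\ge c$ on $U$, the second integral is bounded in absolute value by $CTI_\epsilon+o(1)$ as $\epsilon\to0$.

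The last two integrands are supported in $\mathcal B$, where $|Z||\nabla\zeta|\le C$. By (5.3) and (5.5), they contribute at most $CT^2Y$. Letting $\epsilon\to0$ and using (5.12) proves Proposition 7. ∎

## 6. Proofs of Theorem 2 and Corollary 3

### Dyadic decomposition

Let $b(E)=(1-E)_+^{\gamma+1}$ and $f(s)=b(s^2)$. The function $f$ is a sum of compactly supported smooth multiples of $(1\mp s)_+^{\gamma+1}$. Hence
$$\hat f(t)=e^{-it}\alpha_+(t)+e^{it}\alpha_-(t),\qquad|\alpha_\pm^{(k)}(t)|\le C_k(1+|t|)^{-\gamma-2-k}.$$
An even dyadic partition of unity in $t$ gives $f=\sum_{T=1,2,4,\dots}T^{-\gamma-1}f_T$. Each $f_T$ is real and even, has Fourier transform supported in $[-T,T]$, and satisfies
$$|f_T^{(k)}(s)|\le C_{k,l}\,T^k\big(1+T\big||s|-1\big|\big)^{-l}\qquad\text{for all }k,l .$$

The functions $b_T(E)=f_T(\sqrt E)$ are $T$-adapted, uniformly in $T$. For $E\ge\frac14$ the required bounds follow from the chain rule. On $[-\frac12,\frac12]$ the function $f_T$ is even and is $O(T^{-l})$ with all derivatives, for every $l$. So $b_T$ extends smoothly to $E<0$, with the same bounds and with support in $[-1,\infty)$.

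### Summation

Assume $r\ge1$. For $T\le r/2$ we use Proposition 7.

For $T>r/2$ we use $|\mathcal Lb_T(s^2)|\le CT(1+r|s-1|)^{-d-1}$ for $s\ge0$. By Theorem 1(b) and $|\Omega|\le r|\partial\Omega|$, each interval $[s,s+1/r]$ contains at most $C|\partial\Omega|(1+s)^{d-1}$ of the numbers $\sqrt{E_j}$. Also $|\Omega|\,|a(\mathcal Lb_T)|\le CT|\Omega|/r$. Hence $|\mathcal E(\mathcal Lb_T)|\le CT|\partial\Omega|$.

Since $\gamma>0$, the series converges, and
$$|\mathcal E(\mathcal Lb)|\le C|\partial\Omega|\Big(\frac1r\sum_{T\le r/2}T^{1-\gamma}\log(2T)+\sum_{T>r/2}T^{-\gamma}\Big)\le C|\partial\Omega|\,\varepsilon_\gamma(r). \tag{6.1}$$

### Proof of Theorem 2

Put
$$Q_\gamma(z)=z^{-\gamma-\frac{d-1}2}\big(R_\gamma(z)-L_{\gamma,d}|\Omega|z^{\gamma+\frac d2}\big)-\frac\sigma4L_{\gamma,d-1}|\partial\Omega| .$$
Direct computation gives
$$\mathcal Lb=(2\gamma+d+1)(1-E)_+^{\gamma+1}-2(\gamma+1)(1-E)_+^\gamma,$$
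$$(2\gamma+d+1)L_{\gamma+1,d-1}=2(\gamma+1)L_{\gamma,d-1}.$$
So (6.1), applied to $\sqrt z\,\Omega$, says that for $r\sqrt z\ge1$,
$$\big|2(\gamma+1)Q_\gamma(z)-(2\gamma+d+1)Q_{\gamma+1}(z)\big|\le C|\partial\Omega|\,\varepsilon_\gamma(r\sqrt z). \tag{6.2}$$
Since $R_{\gamma+1}'=(\gamma+1)R_\gamma$, the expression inside the absolute value equals $2zQ_{\gamma+1}'(z)$. By (1.2), $Q_{\gamma+1}(z)\to0$ as $z\to\infty$. Therefore
$$|Q_{\gamma+1}(z)|\le C|\partial\Omega|\int_{r\sqrt z}^\infty\varepsilon_\gamma(\Lambda)\frac{d\Lambda}\Lambda\le C|\partial\Omega|\,\varepsilon_\gamma(r\sqrt z).$$
Inserting this into (6.2) gives the same bound for $Q_\gamma$. ∎

### Proof of Corollary 3

Write $W=W_k$, so that $k=L_{0,d}|\Omega|W^{d/2}$. If $W\le p^2$, every term is $O(p^2)$ by Theorem 1(b). Otherwise $r\sqrt W\ge1$, and we write
$$\sum_{j\le k}E_j=kE_k-R_1(E_k)=kW-R_1(W)+\int_W^{E_k}(k-N(z))\,dz .$$
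By monotonicity of $N$ and Theorem 1(b), the integral is bounded in absolute value by
$$|E_k-W|\,|k-N(W)|\le Cp\sqrt W\cdot|\partial\Omega|W^{\frac{d-1}2}\le Cp^2k .$$
Now insert Theorem 2 for $R_1(W)$, and use $L_{1,d}=\frac2{d+2}L_{0,d}$ and $1\le pr\le d$. ∎

## References

- [B] M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.
- [BI] M. Bronstein and V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients I*; V. Ivrii, part *II*; Comm. Partial Differential Equations 28 (2003).
- [C] R. Courant, *Über die Eigenwerte bei den Differentialgleichungen der mathematischen Physik*, Math. Z. 7 (1920).
- [D] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).
- [FL1] R. L. Frank and S. Larson, *Two-term spectral asymptotics for the Dirichlet Laplacian in a Lipschitz domain*, J. Reine Angew. Math. 766 (2020).
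- [FL2] R. L. Frank and S. Larson, *Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains*, Invent. Math. (2025); arXiv:2407.11808.
- [HPS] E. M. Harrell II, L. Provenzano and J. Stubbe, *Complementary asymptotically sharp estimates for eigenvalue means of Laplacians*, arXiv:1806.10366.
- [HS] E. M. Harrell II and J. Stubbe, *On trace identities and universal eigenvalue estimates for some partial differential operators*, Trans. Amer. Math. Soc. 349 (1997).
- [He] A. Henrot, *Extremum Problems for Eigenvalues of Elliptic Operators*, Birkhäuser, 2006.
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
- [I] V. Ivrii, *Second term of the spectral asymptotic expansion of the Laplace–Beltrami operator on manifolds with boundary*, Funct. Anal. Appl. 14 (1980).
- [J] P. W. Jones, *Rectifiable sets and the traveling salesman problem*, Invent. Math. 102 (1990).
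- [JL] R. Jiang and F. Lin, *Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law*, Comm. Pure Appl. Math. (2026); arXiv:2507.04307.
- [LY] P. Li and S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [NS] Yu. Netrusov and Yu. Safarov, *Weyl asymptotic formula for the Laplacian on domains with rough boundaries*, Comm. Math. Phys. 253 (2005).
- [P] *Strict Dirichlet Pólya inequality for simply connected planar domains*, preprint, arXiv:2610.13139.
- [Pe] V. V. Peller, *Hankel operators in the perturbation theory of unitary and self-adjoint operators*, Funct. Anal. Appl. 19 (1985).
- [Pt] V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.
- [S] R. Seeley, *A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\mathbb R^3$*, Adv. Math. 29 (1978); *An estimate near the boundary for the spectral function of the Laplace operator*, Amer. J. Math. 102 (1980).
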